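# Random Tree Embeddings via Shortest Path Deletion: A Dichotomy for Minor-Closed Families

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which minor-closed families of weighted graphs embed into random trees with bounded distortion. Gupta, Newman, Rabinovich and Sinclair showed that the graphs of treewidth 2 require distortion $\Omega(\log n)$. We prove that this is the only obstruction: if $X$ is an $h$-vertex graph of treewidth at most 2, then every weighted $X$-minor-free graph embeds into a random tree with distortion $h^{O(h)}$. Hence the optimal distortion of every minor-closed family is either $\Theta(1)$ or $\Theta(\log n)$. Bounded distortion was known in special cases, chiefly $k$-outerplanar graphs and graphs of bounded pathwidth.

The proof adapts the shortest path decompositions of Abraham, Filtser, Gupta and Neiman. After a graph is sparsified and split along its separating edges, deleting one shortest path lowers the number of parallel routes between two terminals.

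## 1 Introduction

Random tree embeddings are a standard way to transfer approximation and online algorithms from trees to general networks [Bar96, FRT04]. A *tree embedding* of a finite metric $(V,d)$ with *distortion* $D$ is a random weighted tree $T$ with $V\subseteq V(T)$ such that, for all $x,y\in V$,
$$d_T(x,y)\ge d(x,y)\ \text{ always},\qquad \mathbb E\,d_T(x,y)\le D\cdot d(x,y).$$
The first condition is called *domination*. Vertices of $T$ outside $V$ can be removed at a constant loss [Gup01]. Every $n$-point metric has a tree embedding with distortion $O(\log n)$ [FRT04].

For a connected graph $G$, let $c(G)$ be the least distortion that can be achieved for the shortest path metric under every choice of edge lengths. This parameter cannot increase when we pass to a minor, which leads to a basic question: *on which minor-closed families is $c$ bounded?*

Gupta, Newman, Rabinovich and Sinclair [GNRS04] gave the first answers. They showed that $c$ is bounded on outerplanar graphs and unbounded on graphs of treewidth 2. Chekuri et al. [CGNRS06] proved $c(G)\le 2^{O(k)}$ for $k$-outerplanar graphs, and Chang et al. [CCELV26] recently made this bound polynomial in $k$. Lee and Sidiropoulos [LS13] proved that $c$ is bounded on graphs of bounded pathwidth, and so on every family that excludes a forest. To our knowledge, the general question has remained open.

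### 1.1 Our Results

We give a complete answer.

**Theorem 1 (Excluding a Series-Parallel Graph).** *Let $X$ be a graph of treewidth at most 2 with $h\ge3$ vertices. Every connected $X$-minor-free graph $G$ satisfies $c(G)\le h^{O(h)}$.*

The hypothesis on $X$ cannot be weakened, as the diamond graphs $D_k$ show. They have treewidth at most 2 and $\Theta(4^k)$ vertices, and are defined in Section 2.

**Theorem 2 ([GNRS04]).** *$c(D_k)=\Omega(k)$.*

Together with [FRT04], these theorems yield a dichotomy.

**Corollary 1.** *Let $\mathcal G$ be a minor-closed family. If some graph of treewidth at most 2 is missing from $\mathcal G$, then $c$ is bounded on $\mathcal G$. Otherwise the maximum of $c$ over the $n$-vertex graphs of $\mathcal G$ is $\Theta(\log n)$.*

| Graph family | Our result | Previous results |
|---|---|---|
| $k$-outerplanar | bounded | $2^{O(k)}$ [CGNRS06], $\mathrm{poly}(k)$ [CCELV26] |
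| Excluded forest | bounded | bounded [LS13] |
| Excluded $K_{2,m}$ | bounded | $O(\log n)$ [FRT04] |
| Excluded outerplanar graph | bounded | $O(\log n)$ [FRT04] |
| Excluded graph of treewidth 2 | bounded | $O(\log n)$ [FRT04] |

*Table 1: Distortion of tree embeddings. For the first two rows, the specialized results have better constants than ours.*

The same dividing line applies to transportation metrics. A tree embedding of a space gives an $\ell_1$ embedding of its 1-Wasserstein metric with the same distortion [Cha02], while the 1-Wasserstein metrics over the diamond graphs have unbounded $\ell_1$ distortion [BGS23]. So the Wasserstein metrics over a minor-closed family embed into $\ell_1$ with bounded distortion exactly when the family omits a graph of treewidth at most 2.

### 1.2 Technical Ideas

Abraham, Filtser, Gupta and Neiman [AFGN22] embed a graph into $\ell_p$ by deleting a shortest path and recursing. The path has a trivial metric, and deleting a well-chosen one lowers the pathwidth. Their procedure has unbounded depth on our families, even on binary trees. We therefore combine it with operations whose cost does not accumulate.

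**Shortest paths and parallel routes.** Suppose that two terminals are joined by at most $j$ parallel routes, each with an inner vertex. One would like a shortest path between the terminals to use up one route. This fails when the path bypasses a complicated piece by a single edge. We first pass to a greedy spanner, in which every edge is much shorter than any detour around it. In such a graph, gluing along edges costs only a constant factor in total, as in the slack argument of [GNRS04]. So we may assume that no edge separates the graph. Then deleting a shortest path does lower $j$. This handles $K_{2,m}$-minor-free graphs.

**Hard subgraphs.** For the general case we build the excluded diamond by alternate series and parallel compositions. Call a 2-connected subgraph *hard* if it has large distortion. By induction, it contains the previous pattern between any two of its vertices. We choose hard subgraphs greedily by diameter, and show that it suffices to embed the metric on the chosen ones.

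If no two hard subgraphs lie in parallel, their metric reduces to $K_{2,16}$-minor-free graphs. If no two lie in series, it reduces to a ladder that branches like a tree. We embed such a ladder by cutting it periodically with a random shift, where the period follows the local width. This resembles the shifted, scale-dependent sawtooth of [AFGN22].

### 1.3 Other Related Work

Our Peeling Lemma is a form of the peeling lemma of Lee and Sidiropoulos [LS09]. We include a proof because we need a slightly different statement. Random connected retractions [EGKRTT14] were used to embed a terminal set into trees by Lee, Mendel and Moharrami [LMM15]. Induction on minor models whose branch sets contain prescribed subgraphs appears in work on weak coloring numbers; see Hodor et al. [HLMR24].

Recent preprints [OAI26] show that planar graphs and graphs of bounded treewidth embed into $\ell_1$ with bounded distortion. By Theorem 2, those results have no analogue for trees, and we do not use them. If the host graph may have treewidth $O(\log n/\varepsilon)$, then minor-free graphs admit expected distortion $1+\varepsilon$ [Le26].

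## 2 Preliminaries and Notation

Graphs are finite, and simple unless stated otherwise. A 2-connected graph has at least three vertices. We often use Menger's theorem in this form: in a 2-connected graph, any two sets of size at least two are joined by two disjoint paths, each meeting the sets only in its ends.

*Distortion.* Edge lengths $w$ are nonnegative, and $d_G$ is the shortest path distance. For $Z\subseteq V(G)$, let $c(G;Z)\ge1$ be the least $D$ such that $(Z,d_G)$ has a tree embedding with distortion $D$ for every $w$. Thus $c(G)=c(G;V(G))$. By compactness the least value is attained, and in proving upper bounds we may assume that all lengths are positive. When $Z=V(G)$, it suffices to bound the expected stretch of each edge.

**Observation 1.**

1. *If $G'$ is a connected minor of $G$, then $c(G')\le c(G)$.*
2. *If $Z$ contains every cut vertex of $G$, then $c(G;Z)\le\max_B c(B;Z\cap V(B))$, where $B$ ranges over the blocks of $G$.*
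3. *Every cycle $C$ has $c(C)\le2$.*

For (1), give contracted edges length zero and deleted edges a large length. For (2), glue the trees at the cut vertices. For (3), delete one edge, chosen with probability proportional to its length.

*Minor-free graphs.* Fix $h\ge3$. The following two results hold with a parameter $1\le\beta=O(h)$, for every connected weighted $K_h$-minor-free graph $G$.

**Fact 1 ([Fil19], building on [AGGNT19]).** *For every $\Delta>0$ there is a random partition of $V(G)$ into connected sets $C$ with $\operatorname{diam}(G[C])\le\Delta$, in which each edge $e$ is cut with probability at most $\beta w(e)/\Delta$.*

**Fact 2 ([EGKRTT14]).** *For every nonempty $Z\subseteq V(G)$ there is a random partition of $V(G)$ into connected sets, each containing exactly one vertex of $Z$, with the following property. Contract the sets to obtain a graph $R$ on $Z$, and give each edge $zz'$ of $R$ length $d_G(z,z')$. Then $\mathbb E\,d_R\le\beta\,d_G$ on $Z$.*

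*Two-terminal graphs.* Let $H$ be a graph with an ordered pair of terminals. We say that $G$ *contains $H$ at $(u,v)$* if $G$ has a minor model of $H$ in which the branch sets of the terminals contain $u$ and $v$, respectively. Otherwise $G$ *avoids $H$ at $(u,v)$*. Here $u\ne v$. By Menger's theorem, if a 2-connected graph avoids $H$ at some pair, then so does each of its 2-connected subgraphs.

Write $H\circ H$ and $H\parallel H$ for the series and parallel compositions of two copies of $H$. The diamond graphs are given by $D_0=K_2$ and
$$D_{k+1}=(D_k\circ D_k)\parallel(D_k\circ D_k).$$
The terminals of $K_{2,j}$ are the two vertices on its first side. Our induction concerns the quantity
$$\tau(H):=\sup\{c(G): G\text{ is 2-connected, }K_h\text{-minor-free, and avoids }H\text{ at some pair}\},$$
where the supremum of the empty set is 1. In particular, $\tau(K_2)=\tau(K_{2,1})=1$.

### 2.1 Two Embedding Tools

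The first tool extends an embedding of a subset to the whole graph. Its proof is in Section 6.

**Lemma 1 (Peeling Lemma).** *There is $2\le\gamma=O(h)$ with the following property. Let $G$ be a connected $K_h$-minor-free graph with positive lengths, and let $\emptyset\ne Z\subseteq V(G)$, $a\ge0$ and $b\ge1$. Suppose that:*

1. *$T_0$ is a random tree containing $Z$, with $\mathbb E\,d_{T_0}\le a\,d_G$ on $Z$;*
2. *$c(G[C])\le b$ for every connected $C\subseteq V(G)\setminus Z$ with $\operatorname{diam}(G[C])\le d_G(C,Z)/3$.*

*Then $T_0$ extends to a random tree $T$ containing $V(G)$ such that $\mathbb E\,d_T(x,y)\le\gamma(a+b)\,w(xy)$ for every edge $xy$. The extension attaches trees at single vertices of $Z$, and each attached tree dominates $d_G$ on the vertices of $G$ that it contains.*

In particular, if $T_0$ dominates $d_G$ on $Z$, then $T$ is a tree embedding with distortion $\gamma(a+b)$.

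For a tree $Y$, the graph $Y\boxtimes K_2$ has a pair of vertices for each node of $Y$. Two vertices are adjacent if their nodes are equal or adjacent. The second tool is proved in Section 7.

**Lemma 2 (Ladder Lemma).** *$c(Y\boxtimes K_2)\le19$ for every tree $Y$.*

## 3 Deleting a Shortest Path

An edge $pq$ of a 2-connected graph $K$ is *separating* if $K-p-q$ is disconnected. In the absence of such edges and of short cycles, one shortest path suffices to make progress.

**Lemma 3 (Shortest Path Lemma).** *Let $j\ge1$. Let $K$ be a 2-connected $K_h$-minor-free graph with girth at least 5 and no separating edge. If $K$ avoids $K_{2,j+1}$ at $(u,v)$, then $c(K)\le3\gamma\,\tau(K_{2,j})$.*

*Proof.* Fix positive lengths. Let $P$ be a shortest $u$–$v$ path among those that do not use the edge $uv$. Then $P$ has at least three vertices. Distances in $K$ between vertices of $P$ are realized in $P$, together with the edge $uv$ if it is present. So $(V(P),d_K)$ has a tree embedding with distortion 2.

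We show that every 2-connected subgraph $F$ of $K-P$ avoids $K_{2,j}$ at some pair. Observation 1 and the Peeling Lemma with $Z=V(P)$ then give $c(K)\le\gamma(2+\tau(K_{2,j}))$, as required.

It suffices to find disjoint connected sets $U,W,I$ such that:

- $u\in U$ and $v\in W$;
- each of $U,W$ meets $F$ in exactly one vertex;
- $I$ is disjoint from $F$ and adjacent to both $U$ and $W$.

Indeed, a model of $K_{2,j}$ in $F$ at those two vertices would then extend to a model of $K_{2,j+1}$ at $(u,v)$.

Call two disjoint $F$–$P$ paths a *fan*. If a fan ends at nonconsecutive vertices of $P$, let $I$ be the part of $P$ strictly between them. The two remaining parts of $P$, each with its fan path, serve as $U$ and $W$. So assume that every fan ends at consecutive vertices.

Take a fan $Q_1,Q_2$ with ends $x_1,x_2$, and let $D$ be the component of $K-P$ containing $F$. The edge $x_1x_2$ is not separating, so $D$ has a third neighbor $x_0$ on $P$. By symmetry, $x_0,x_1,x_2$ appear in this order from $u$ to $v$. Let $Q_0$ be a path from $x_0$ through $D$, stopped at its first vertex $y$ in $F\cup Q_1\cup Q_2$.

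If $y\notin Q_2$, then rerouting $Q_1$ along $Q_0$ gives a fan ending at $x_0,x_2$, which is impossible. So $y\in Q_2$. Let $Q_2'$ be the part of $Q_2$ from $F$ to $y$, and let $Q_2''$ be the part from $y$ to $x_2$. The paths $Q_2'\cup Q_0$ and $Q_1$ form a fan, so $x_0$ and $x_1$ are consecutive.

The paths $Q_0$, $x_0x_1x_2$ and $Q_2''$ now form a cycle, which has at least five edges. Hence $Q_0$ or $Q_2''$ has an inner vertex.

- If $Q_0$ does, let $I$ be its interior, $U=P[u,x_1]\cup Q_1$ and $W=P[x_2,v]\cup Q_2$.
- If $Q_2''$ does, let $I$ be its interior, $U=P[u,x_0]\cup Q_0\cup Q_2'$ and $W=P[x_1,v]\cup Q_1$.

In both cases the three sets are as required. ∎

Next we remove the two extra hypotheses.

**Lemma 4.** *$\tau(K_{2,j+1})\le12\gamma^3\,\tau(K_{2,j})$ for all $j\ge1$. Consequently $\tau(K_{2,16})\le h^{O(1)}$.*

*Proof.* Let $G$ be 2-connected and $K_h$-minor-free, avoiding $K_{2,j+1}$ at some pair, and fix positive lengths. Build the greedy spanner $G_1$ [ADDJS93]: scan the edges by nondecreasing length, and keep an edge $e$ only if its ends are at distance more than $2\gamma w(e)$ in the graph kept so far. Then $d_G\le d_{G_1}\le2\gamma d_G$.

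By considering the last edge added to a cycle, we see that every cycle of $G_1$ is more than $2\gamma+1$ times as long as its longest edge. Thus $G_1$ has girth at least 5, and
$$d_{G_1-e}(p,q)>2\gamma\,w(e)\qquad\text{for every edge }e=pq\text{ of }G_1.\tag{1}$$

Put $b=3\gamma\,\tau(K_{2,j})$. It suffices to embed each 2-connected block of $G_1$ with distortion $2\gamma b$, since $2\gamma\cdot2\gamma b=12\gamma^3\tau(K_{2,j})$.

Split the block repeatedly along separating edges, keeping the edge on both sides. This writes it as $K^1\cup\dots\cup K^m$. Each $K^i$ is 2-connected and has no separating edge, and for $i>1$ it meets $K^1\cup\dots\cup K^{i-1}$ in exactly one edge and its ends. Each $K^i$ avoids $K_{2,j+1}$ at some pair, so $c(K^i)\le b$ by Lemma 3.

We add the pieces in order. We maintain a random tree that dominates $d_{G_1}$ and gives every edge added so far expected stretch at most $2\gamma b$. For $K^1$ such a tree exists because $c(K^1)\le b$.

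Suppose that $K^i$ is attached along $e=pq$, and let $T_0$ be the current tree. By (1),
$$\mathbb E\,d_{T_0}(p,q)\le2\gamma b\,w(e)\le b\,d_{K^i-e}(p,q).$$
Apply the Peeling Lemma to $K^i-e$ with $Z=\{p,q\}$ and $a=b$. The new edges have expected stretch at most $2\gamma b$. The attached trees dominate $d_{K^i-e}\ge d_{G_1}$, so domination is preserved. ∎

## 4 Contracting the Hard Subgraphs

Given $b\ge1$, call a graph $F$ *hard* if it is 2-connected and $c(F)>b$. For a family $\mathcal F$ of disjoint hard subgraphs of $G$, let $G/\mathcal F$ be obtained by contracting each of them to a vertex. Let $Z_{\mathcal F}$ be the set of contracted vertices.

**Lemma 5 (Contraction Lemma).** *Let $G$ be connected and $K_h$-minor-free. Suppose that $c(G/\mathcal F;Z_{\mathcal F})\le a$ for every nonempty family $\mathcal F$ of disjoint hard subgraphs. Then $c(G)\le\gamma(3a+b)$.*

*Proof.* If $G$ has no hard subgraph, then $c(G)\le b$ by Observation 1. Otherwise fix positive lengths, and measure the diameters of hard subgraphs in $d_G$.

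Scan the hard subgraphs by nondecreasing diameter. Select $F$ if its distance from every previously selected subgraph exceeds $\operatorname{diam}F$. Let $\mathcal F$ be the selected family. Pick one vertex in each member, call the resulting set $Z$, and identify it with $Z_{\mathcal F}$. The selection rule gives
$$d_G(F,F')>\max\{\operatorname{diam}F,\operatorname{diam}F'\}\quad\text{for distinct }F,F'\in\mathcal F,\tag{2}$$
$$d_G(F,Z)\le2\operatorname{diam}F\quad\text{for every hard subgraph }F.\tag{3}$$

Let $G/\mathcal F$ inherit its lengths from $G$, keeping the shortest of any parallel edges. A shortest path in $G/\mathcal F$ between vertices of $Z$ splits into segments, each of which is a path of $G$ between two distinct members of $\mathcal F$. By (2), the representatives of these members are at distance at most three times the length of the segment. Hence $d_{G/\mathcal F}\le d_G\le3d_{G/\mathcal F}$ on $Z$. So $(Z,d_G)$ has a tree embedding with distortion $3a$.

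Let $C$ be a set as in condition 2 of the Peeling Lemma. If $G[C]$ contained a hard subgraph $F$, then (3) would give
$$0<d_G(C,Z)\le2\operatorname{diam}F\le\tfrac23d_G(C,Z),$$
which is impossible. Thus $c(G[C])\le b$, and the Peeling Lemma finishes the proof. ∎

## 5 The Analysis

The two main lemmas show that each composition costs a factor depending only on $h$.

**Lemma 6 (Parallel Bound).** *$\tau(H\parallel H)\le h^{O(1)}\,\tau(H)$.*

**Lemma 7 (Series Bound).** *$\tau(H\circ H)\le h^{O(1)}\,\tau(H)$.*

*Proof of Theorem 1.* The two lemmas give $\tau(D_k)\le h^{O(k)}$.

The graph $X$ is a subgraph of a 2-tree on $h$ vertices, which is a two-terminal series-parallel graph with fewer than $2h$ edges. The diamond $D_m$ contains $D_{m-1}$, and both compositions of two copies of $D_{m-1}$, at its terminals. By induction, it therefore contains every two-terminal series-parallel graph with at most $m$ edges. Hence $X$ is a minor of $D_{2h}$.

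An $X$-minor-free graph $G$ thus excludes both $K_h$ and $D_{2h}$. Applying Observation 1 to its blocks gives $c(G)\le\tau(D_{2h})\le h^{O(h)}$. ∎

In both proofs below we set $b=\tau(H)$, which we may assume is finite. By the definition of $\tau$,

> (∗) every hard $K_h$-minor-free graph contains $H$ at every ordered pair of distinct vertices.

### 5.1 Parallel Composition: Proof of Lemma 6

Let $G$ be 2-connected and $K_h$-minor-free, and suppose that it avoids $H\parallel H$ at $(u,v)$.

**Claim 1.** *$G$ has no model of $K_{2,16}$ in which each of the 16 middle branch sets contains a hard subgraph.*

*Proof.* Suppose it has one. Extend the model to a partition of $V(G)$ into connected sets $A,B,X_1,\dots,X_{16}$, where each $X_i$ is adjacent to $A$ and $B$ and contains a hard subgraph $F_i$.

*Placing the terminals.* We first obtain a partition into connected sets $U\ni u$, $W\ni v$ and six of the middle sets, each adjacent to both $U$ and $W$.

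Merge into $A$ any middle set containing $u$ or $v$. At least 14 remain. If $u$ and $v$ lie in different sets among $A,B$, take these as $U,W$ and absorb the surplus middle sets.

Otherwise, say $u,v\in A$. Take two disjoint paths from $\{u,v\}$ to $V(G)\setminus A$. Their initial segments extend to a partition of $A$ into connected sets $A_u\ni u$ and $A_v\ni v$, each with a neighbor outside $A$. One of them, say $A_u$, is adjacent to at least seven middle sets. The set $A_v$ can be joined to $B$ using at most one middle set. Keep six other middle sets adjacent to $A_u$, put $U=A_u$, and let $W$ be everything else.

*Attaching two hard subgraphs.* For each of the six indices $i$, take two disjoint paths from $F_i$ to $V(G)\setminus X_i$. There are 12 paths and 15 pairs of indices. So there is a pair such that no path of either index ends in the other's middle set. Merge the other four middle sets into $U$.

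Let $i$ belong to this pair. Its two paths now end in $U\cup W$. Suppose that both end in the same set, say $U$. Follow a path from $W$ through $X_i$ until it first meets $F_i$ or one of the two paths. Use it to reroute the path it meets, or to replace either path if it meets neither. We obtain disjoint paths from distinct vertices of $F_i$ to $U$ and to $W$, with their interiors in $X_i$.

By (∗), $F_i$ contains $H$ at these two vertices. The two indices of the pair together give $H\parallel H$ at $(u,v)$, a contradiction. ∎

Let $\mathcal F$ be a nonempty family of disjoint hard subgraphs, and apply Fact 2 to $G/\mathcal F$ and $Z_{\mathcal F}$. Every vertex of the resulting graph $R$ represents a connected set of $G$ that contains a hard subgraph. By Claim 1, $R$ is $K_{2,16}$-minor-free, so $c(R)\le\tau(K_{2,16})$.

Since $d_R$ dominates the distances between the terminals, $c(G/\mathcal F;Z_{\mathcal F})\le\beta\,\tau(K_{2,16})$. Lemmas 4 and 5 now give $c(G)\le\gamma(h^{O(1)}+b)$. ∎

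### 5.2 Series Composition: Proof of Lemma 7

Let $G$ be 2-connected and $K_h$-minor-free, and suppose that it avoids $H\circ H$ at $(u,v)$. Let $\mathcal F$ be a nonempty family of disjoint hard subgraphs. We prove that
$$c(G/\mathcal F;Z_{\mathcal F})\le19\gamma b.\tag{4}$$
The Contraction Lemma then gives $c(G)\le58\gamma^2b$.

**Replacing hard subgraphs by edges.** Since $G$ is 2-connected, every cut vertex of $G/\mathcal F$ lies in $Z_{\mathcal F}$. By Observation 1, it suffices to treat one 2-connected block $B$ of $G/\mathcal F$ that meets $Z_{\mathcal F}$.

Let $G_B$ be the subgraph of $G$ induced by the preimage of $B$. Two disjoint paths from $u,v$ to $G_B$ end at vertices $u',v'$, and $G_B$ avoids $H\circ H$ at $(u',v')$.

Consider $F\in\mathcal F$ inside $G_B$. At least two vertices of $F$ have neighbors in $G_B-F$, since a unique such vertex would be a cut vertex of $G$. Partition $F$ into two connected parts, each containing one of these two vertices. If $F$ contains both $u'$ and $v'$, choose the parts to separate them as well. This is possible by Menger's theorem in $F$.

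Contract every part to a vertex, and *mark* the edge between the two parts of each $F$. Call the resulting graph $J$, and keep the names $u',v'$ for their distinct images. The marked edges form a matching $M$, and $J/M=B$. Moreover, $J$ is 2-connected. Indeed, it arises from $B$ by splitting vertices into edges so that both ends keep another neighbor.

As the edges of $M$ may be given length zero, (4) follows once we show
$$c(J;V(M))\le19\gamma b.\tag{5}$$

A *link* is a marked edge or a hard subgraph of $J$.

**Claim 2.** *There are no disjoint links $L_1,L_2$ together with three disjoint paths, from $u'$ to $L_1$, from $L_1$ to $L_2$, and from $L_2$ to $v'$, that meet the links only in those ends.*

*Proof.* Undo the contractions. A marked link becomes a member of $\mathcal F$ that is entered and left at distinct vertices. By (∗), it contains $H$ at these vertices. A hard link contains $H$ at its two attachments, again by (∗), and this model lifts to $G_B$. Thus $G_B$ would contain $H\circ H$ at $(u',v')$. ∎

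**The structure of $J$.** Add a new edge $e_0=u'v'$, possibly parallel to an existing edge. We use two classical results.

- *Tutte's decomposition* [Tut66]. A 2-connected multigraph is described by a tree of *skeletons*. Each skeleton is a cycle, a bond (two vertices with parallel edges), or a simple 3-connected graph. Every edge of the multigraph is a real edge of exactly one skeleton. Adjacent skeletons share two vertices, joined in both by a *virtual* edge. The skeletons containing a given vertex form a subtree. A virtual edge $e$ represents the subgraph formed by the real edges on its far side, and this subgraph together with $e$ is 2-connected.
- *Lovász's theorem* [Lov79, §6]. Three pairwise disjoint edges of a 3-connected graph lie on a common cycle unless their deletion disconnects the graph.

Root the decomposition of $J+e_0$ at the skeleton containing $e_0$. The *top edge* of a skeleton is the virtual edge leading to its parent, or $e_0$ at the root. Any other edge is *heavy* if it is marked or represents a subgraph containing a marked edge. Otherwise it is *light*. A skeleton is *active* if it has a heavy edge.

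A virtual edge can be replaced by a path through any prescribed edge of the subgraph it represents. So Claim 2 implies that no cycle of a skeleton contains its top edge and two heavy edges.

**Claim 3.** *Every active skeleton $S$, with top edge $f$, is of one of the following types.*

1. *$S$ is a bond or has exactly one heavy edge.*
2. *$S$ has exactly two heavy edges. Together with $f$ they form a matching whose deletion leaves two components, and each of the three edges joins these components.*
3. *$S$ is 3-connected, all heavy edges contain the same end $s$ of $f$, and $c(S-s)\le\gamma b$.*

*Proof.* If $S$ is not of type 1, it has at least two heavy edges and is not a cycle. So it is 3-connected. Let $e_1,e_2$ be heavy edges. They do not lie on a cycle with $f$.

The three edges $f,e_1,e_2$ therefore do not form a triangle. They do not form a path, since deleting its two inner vertices leaves $S$ connected. They do not form a two-edge path and a disjoint edge, since we could delete the middle vertex of the path and apply Menger's theorem. So they form a star or a matching.

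In the matching case they form an edge cut, by Lovász's theorem and 3-edge-connectivity. A third heavy edge $e_3$ would make $\{f,e_1,e_3\}$ an edge cut as well, since $f$ and $e_1$ are disjoint. The symmetric difference $\{e_2,e_3\}$ would then be an edge cut, which is impossible. So $S$ has type 2.

Otherwise every such triple is a star. Then all heavy edges contain the same end $s$ of $f=st$. Put $N=S-s$. This graph is 2-connected and has only light edges, so it is a minor of $J$. Fix a heavy edge $st_1$.

Suppose that $N-t_1$ has a hard subgraph $N_0$. Take two disjoint paths in $N$ from $\{t_1,t\}$ to $N_0$, and expand the virtual edges as follows.

- The top edge gives disjoint paths from $\{u',v'\}$ to $\{s,t\}$.
- The edge $st_1$ becomes a path through a marked edge.
- The graph $N_0$ becomes a subdivision of itself, which is hard and disjoint from that marked edge.

This contradicts Claim 2. Hence every connected subgraph of $N-t_1$ has $c\le b$. The Peeling Lemma with $Z=\{t_1\}$ and $a=0$ gives $c(N)\le\gamma b$. ∎

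**Reducing to a ladder.** Fix lengths on $J$ and write $d=d_J$. Give each skeleton edge the $d$-distance between its ends as its length. The *portals* of an active skeleton are the ends of its top edge and of its heavy edges.

We construct a random tree $Y$ and a connected weighted subgraph $L$ of $Y\boxtimes K_2$. Create a node for $e_0$ and a node for each heavy edge. A heavy virtual edge and the corresponding top edge share their node. The two vertices at a node are copies of the ends of its edge, and we join them by an edge of length equal to their $d$-distance. For each active skeleton, connect the nodes of its top and heavy edges as follows.

- *Type 1.* Make every heavy node adjacent to the top node. For each such adjacency, include all four edges between the two pairs, with their $d$-distances as lengths.
- *Type 2.* Add a new node adjacent to all three nodes. Each of the two components contains three portals, and their $d$-distances are realized exactly by a star. Use the two vertices of the new node as the centers of these two stars.
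- *Type 3.* Sample a tree embedding $T_N$ of $N=S-s$ with distortion $\gamma b$. Each vertex $y$ of $T_N$ becomes a node, consisting of $y$ and a copy of $s$. Keep the edges of $T_N$, and join the copies of $s$ along $T_N$ by edges of length zero. For $y\in V(N)$, join $y$ to its copy of $s$ by an edge of length $d(s,y)$. Identify the node of each top or heavy edge $sy$ with the node of $y$.

These pieces are glued at single nodes along the tree of active skeletons, so $Y$ is a tree. All copies of a vertex of $J$ are at distance zero in $L$. Every edge, star and tree used above dominates $d$ on the copies it contains, and distinct pieces meet only in such copies. Hence $d_L\ge d$ on $V(M)$.

For the upper bound, take a shortest path of $J$ between two vertices of $V(M)$. Replace each passage through a subgraph represented by a light edge of an active skeleton by that edge. This does not increase the length. The resulting walk splits into marked edges and light walks, each of which joins two portals within one active skeleton.

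- Marked edges are present in $L$.
- In type 1, any two portals are joined at their $d$-distance.
- In type 2, a light walk stays in one component, where the star preserves $d$.
- In type 3, light edges at $s$ are present in $L$, and all other light edges have expected stretch at most $\gamma b$.

Thus $\mathbb E\,d_L\le\gamma b\cdot d$ on $V(M)$. Applying the Ladder Lemma to $L$ proves (5), and with it Lemma 7. ∎

## 6 The Peeling Lemma: Proof of Lemma 1

Write $\delta(x)=d_G(x,Z)$. Choose $\theta\in[0,1)$ uniformly, and for $i\in\mathbb Z$ let
$$V_i=\{x: 2^{i+\theta}\le\delta(x)<2^{i+1+\theta}\}.$$
Partition each component of $G[V_i]$ into clusters by Fact 1, with $\Delta=2^i/3$. Every cluster $C$ satisfies $\operatorname{diam}(G[C])\le d_G(C,Z)/3$.

For each cluster $C$, sample a tree embedding of $G[C]$ with distortion $b$. Pick $r\in C$, and join $r$ to a nearest vertex of $Z$ by an edge of length $\delta(r)$. The attached tree dominates $d_G$. All these choices are independent of $T_0$.

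For $x\in C$, let $z(x)$ be the vertex at which $C$ is attached. For $x\in Z$, let $z(x)=x$. Conditioned on the clusters,
$$d_G(x,z(x))\le2\delta(x),\qquad\mathbb E\,d_T(x,z(x))\le(b+2)\,\delta(x).$$

Consider an edge $xy$ of length $\ell$, with $\delta:=\delta(x)\le\delta(y)\le\delta+\ell$. If its ends lie in one cluster, their conditional expected distance is at most $b\ell$. Otherwise it is at most
$$(b+2)(2\delta+\ell)+a\,d_G(z(x),z(y))=O(a+b)\,(\delta+\ell).$$

If $\delta=0$, we are done. If $\delta>0$, the ends lie in different sets $V_i$ with probability at most $\log_2(1+\ell/\delta)\le2\ell/\delta$. If both lie in $V_i$, then $2^i>\delta/4$, and Fact 1 separates them with probability at most $12\beta\ell/\delta$. Therefore
$$\mathbb E\,d_T(x,y)\le b\ell+\min\{1,14\beta\ell/\delta\}\cdot O(a+b)(\delta+\ell)=O(\beta)(a+b)\,\ell.\qquad∎$$

## 7 The Ladder Lemma: Proof of Lemma 2

We may assume that lengths are positive and that each edge is a shortest path between its ends. Root $Y$, and call the two vertices at node $x$ by the names $p_x,q_x$. Their edge is the *rung* at $x$, and its length is $\delta_x$.

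For a node $y$ with parent $x$, call $p_xp_y$ and $q_xq_y$ the *rails*. Choose the names from the root downwards so that a shortest of the four edges between the two pairs is a rail. Call it the *short rail*, and let $\lambda_y$ be the length of the other, *long* rail. The triangle inequality gives $|\delta_x-\delta_y|\le2\lambda_y$.

Give the edge $xy$ of $Y$ weight $\omega_y=\min\{1,4\lambda_y/\delta_x\}$, and let $\phi$ denote weighted depth. Choose $\theta\in[0,1)$ uniformly. *Break* $xy$ if $\lfloor\phi(x)+\theta\rfloor\ne\lfloor\phi(y)+\theta\rfloor$, which happens with probability $\omega_y$. The unbroken edges divide $Y$ into subtrees, which we call *regions*.

Let $T$ consist of all short rails, the long rails of unbroken edges, and the rung at the top node of each region. This is a spanning tree, so it dominates the metric. We bound the stretch of each kind of edge. Short rails have stretch 1.

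*Rungs.* Let $x_0,\dots,x_k=x$ be the path from the top of a region to $x$, and put $\delta^*=\max_i\delta_{x_i}$. The weights on this path sum to less than 1, so $\sum_{i\ge1}\lambda_{x_i}\le\delta^*/4$. It follows that $\delta_x\ge\delta^*/2$, and
$$d_T(p_x,q_x)\le\delta_{x_0}+2\sum_{i\ge1}\lambda_{x_i}\le\tfrac32\delta^*\le3\delta_x.$$

*Long rails.* If $xy$ is broken, the ends of its long rail are connected by crossing the pair at $x$, following the short rail, and using the rung at $y$. This route has length at most $3\delta_x+\lambda_y+\delta_y\le4\delta_x+3\lambda_y$. The expected distance is thus at most $3\lambda_y+4\delta_x\omega_y\le19\lambda_y$.

*Diagonals.* A diagonal of length $\ell$ forms a triangle with the short rail and a rung. The short rail has length at most $\ell$, so this rung has length at most $2\ell$. The ends of the diagonal are at distance at most $\ell+3\cdot2\ell=7\ell$ in $T$. ∎

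## 8 Conclusions

We showed that a minor-closed family embeds into random trees with bounded distortion if and only if it omits a graph of treewidth at most 2. We did not optimize the bound $h^{O(h)}$. Can it be made polynomial in $h$, or in the depth of the excluded diamond?

Two further questions remain. Our proof is existential, since it refers to the optimal distortion of subgraphs, and an efficient construction would be useful. Our trees also need not be subgraphs of the input. Does the same characterization hold for random spanning trees?
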